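\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\Sp{\mathbb S^3}
\def\q{\mathbf i}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\len}{length}

\begin{document}

\title{M\"obius energy and average linking of many curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the optimal constant in the inequality between the M\"obius energy and the (bounded) linking numbers of a link with many components. It is $4\pi^2$, whereas Gauss's integral gives $4\pi$. It follows that the least M\"obius energy of the torus link $T(np,nq)$ is asymptotic to $4\pi^2pq\,n^2$, and that nearly optimal links of type $T(n,n)$ converge to the Hopf fibration. The proof rests on a sharp M\"obius invariant inequality between the energy and the average linking number of a random curve. Its extremals are the Seifert fibrations of the three-sphere.
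\end{abstract}

\section{Introduction}

O'Hara \cite{O} introduced the \emph{M\"obius energy}, which for a smooth knot or link $L\subset\mathbb R^3$ reads
\[
E(L)=\int_L\ \lim_{\e\to0}\left(\int_{y\in L,\ |x-y|>\e}\frac{dy}{|x-y|^2}-\frac2\e\right)dx .
\]
Freedman, He and Wang \cite{FHW} proved that it is M\"obius invariant, and that the energy of a knot is at least that of a round circle, which is $0$ in this normalization. If $L$ has components $K_1,\dots,K_n$, then
\begin{equation}\label{split}
E(L)=\sum_iE(K_i)+\sum_{i\ne j}E(K_i,K_j),\qquad E(K,K')=\int_{K\times K'}\frac{dx\,dy}{|x-y|^2},
\end{equation}
where the second sum runs over ordered pairs. The \emph{cross energy} $E(K,K')$ is given by the same formula in $\Sp\subset\mathbb R^4$. O'Hara and Solanes \cite{OS} studied its signed companion, in which $dx\,dy$ is replaced by the scalar product of the line elements, and expressed it as an average of linking numbers with circles. Here we ask how much energy is needed for curves to link each other.

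Two lower bounds are known. Gauss's formula for the linking number $\lambda$ gives $E(K,K')\ge4\pi|\lambda(K,K')|$. Agol, Marques and Neves \cite{AMN} proved that $E(K,K')\ge2\pi^2$ for every non-split pair, with equality for the standard Hopf link. For more components there are natural candidates. Kim and Kusner \cite{KK} constructed critical torus knots and links from orbits of circle actions. The Hopf fibres over $P,P'\in\mathbb S^2$ have cross energy $4\pi^2/|P-P'|$, so that, as discussed by Kusner and Sullivan \cite{KS}, minimizing among links of $n$ Hopf fibres is Thomson's problem for $n$ electrons. Such links have type $T(n,n)$, and the best of them have energy about $4\pi^2n^2$. This is twice the lower bound that follows from \cite{AMN}. For $T(np,nq)$ with $pq\ge2$, the links we construct below exceed Gauss's bound by a factor $\pi$. In this paper we close these gaps.

\bigskip
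Our results are the following. For each integer $\ell\ge1$, every oriented link with $n$ components satisfies (cf.\ Theorem \ref{main})
\begin{equation}\label{mainintro}
\sum_{i\ne j}E(K_i,K_j)\ \ge\ 4\pi^2\sum_{i\ne j}\min\{\lambda(K_i,K_j),\ell\}-o(n^2),
\end{equation}
where the error depends only on $n$ and $\ell$. The constant is optimal, and the truncation at $\ell$ cannot be removed. For coprime $p,q\ge1$ we deduce (cf.\ Theorem \ref{torus})
\[
\lim_{n\to\infty}\frac1{n^2}\inf\{E(L)\ |\ L\text{ is isotopic to }T(np,nq)\}=4\pi^2pq .
\]
Thus Thomson's configurations give asymptotically optimal links of type $T(n,n)$. Conversely, along any asymptotically optimal sequence the components become, after M\"obius transformations, uniformly distributed Hopf fibres (cf.\ Theorem \ref{hopf}).

These statements come from an inequality with no error term. If $\gamma,\gamma'$ are independent random closed curves with the same law, then (cf.\ Theorem \ref{random})
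\begin{equation}\label{randomintro}
\mathbb E\,[E(\gamma,\gamma')]\ \ge\ 4\pi^2\,\big|\mathbb E\,[\lambda(\gamma,\gamma')]\big| .
\end{equation}
The average linking number is the helicity $H(X)$ of the mean current $X$ of the curves, as in Arnold's work \cite{A}. We prove that every divergence-free vector measure of finite energy satisfies (cf.\ Theorems \ref{ineq} and \ref{equality})
\begin{equation}\label{fieldintro}
\int_{\Sp\times\Sp}\frac{d|X|(x)\,d|X|(y)}{|x-y|^2}\ \ge\ 4\pi^2|H(X)| .
\end{equation}
For $X\neq 0$, equality holds exactly when $X=\curl(\xi/|\xi|^2)$ for a nowhere vanishing conformal vector field $\xi$. There is thus a continuous family of inequivalent extremals, which contains all the standard Seifert fibrations.

Freedman and He \cite{FH} used \eqref{fieldintro}, with the constant $4\pi$, to bound helicity by the $L^{3/2}$ norm. The sharp $L^{3/2}$ inequality, a problem going back to Rivi\`ere \cite{R}, was recently proved by Wang and Zhang \cite{WZ}. In dimension three it is a consequence of \eqref{fieldintro} (cf.\ Remark \ref{WZ}). It does not suffice for \eqref{mainintro}, because the $L^{3/2}$ norm is not controlled by the energy.

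To prove \eqref{fieldintro} we pass to the four-dimensional ball. The Newtonian potential of $|X|$ defines a scalar-flat conformal metric there, and we apply a Bochner identity to a suitably chosen closed self-dual $2$-form. The model for this argument is the estimate of Hijazi, Montiel and Zhang \cite{HMZ} for the Dirac operator on a boundary. For Reilly formulas on differential forms see Raulot and Savo \cite{RS}. The pointwise algebra is related to Seaman's refined Kato inequality \cite{S}. A Kato inequality is also used in \cite{WZ}, on the sphere itself and in a different way. We give all computations explicitly, using quaternions.

\section{Divergence-free fields on the three-sphere}

We identify $\mathbb R^4$ with the quaternions, with positive basis $\q_0=1,\q_1,\q_2,\q_3$, and $\mathbb R^3$ with the imaginary quaternions. Let $B$ be the open unit ball. The sphere $\Sp=\partial B$ has the boundary orientation, outer normal $\nu$ and volume $2\pi^2$. Distances are those of $\mathbb R^4$.

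\subsection{Quaternionic description of the curl}

The Killing fields $e_j(x)=\q_jx$, $j=1,2,3$, form a positive orthonormal frame of $\Sp$. They satisfy $[e_1,e_2]=-2e_3$ and its cyclic permutations, so $\curl e_j=2e_j$. We identify the vector field $\sum f_je_j$ with the $\mathbb R^3$-valued function $f=\sum f_j\q_j$. The Laplacian $\Delta=-\sum e_j^2$ acts componentwise. The operator $D=\sum_j\q_je_j$ satisfies
\begin{equation}\label{D}
Df=-\dv f+(\curl f-2f),\qquad D^2+2D=\Delta .
\end{equation}
Hence $(\curl-1)^2=\Delta+1$ on divergence-free fields. If such a field is an eigenfield of $\curl$, then its components are spherical harmonics of some degree $k$, and the eigenvalue is $k+2$ or $-k$. It is not $0$, since $H^1(\Sp;\mathbb R)=0$.

Let $\Pi$ be the $L^2$ projection onto the divergence-free fields. Let $V_+$ be the closed span of the eigenfields with positive eigenvalue. The projection onto $V_+$ is
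\[
\Pi_+=\tfrac12\big(1+(\curl-1)(\Delta+1)^{-1/2}\big)\Pi ,
\]
a pseudodifferential operator of order zero. For a smooth field $A$ we put $Q(A)=\int_{\Sp}\langle A,\curl A\rangle$. Then
\begin{equation}\label{negative}
\Pi_+A=0\quad\Longrightarrow\quad Q(A)\le-\|\Pi A\|_{L^2}^2 .
\end{equation}

\begin{lemma}\label{extension}
Let $f\in V_+$ be smooth, and extend its components harmonically to $\overline B$. Then
\[
\sum_{a=0}^3\bar\q_a\,\partial_af=0\quad\text{in }B,\qquad \partial_\nu f=\curl f-2f\quad\text{on }\Sp .
\]
\end{lemma}

\begin{proof}
The eigenfield expansion of $f$ converges smoothly, so we may assume $\curl f=(k+2)f$. Then the extension is homogeneous of degree $k$, which gives the second equation. For $x\in\Sp$ the vectors $\q_ax$ form an orthonormal basis of $\mathbb R^4$. Hence, by \eqref{D},
\[
\sum_a\bar\q_a\,\partial_af=\sum_a\overline{\q_ax}\;df(\q_ax)=\bar x\,(\partial_\nu f-Df)=0 .
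\]
By homogeneity the same holds in $B$.
\end{proof}

\subsection{Energy and helicity}

A \emph{closed field} is a field $X=\sum X_je_j$ whose components are finite signed measures, with $\dv X=0$ in the sense of distributions. Smooth divergence-free fields are closed fields, and so is the current $[\gamma]$ of a closed Lipschitz curve. We write $|X|$ for the total variation measure of $X$.

\begin{definition}
The \emph{energy} of a positive measure $\mu$ on $\Sp$ is $E(\mu)=\iint|x-y|^{-2}d\mu(x)\,d\mu(y)$. The energy of a closed field is $E(X)=E(|X|)$.
\end{definition}

M\"obius transformations act on closed fields by pushing forward currents. They preserve $E$, because $|\Phi x-\Phi y|^2=|\Phi'(x)|\,|\Phi'(y)|\,|x-y|^2$.

Consider the symmetric operator
\[
Gf=\Delta^{-1}(\curl f-2f)+\frac1{4\pi^2}\int_{\Sp}f ,
\]
where $\Delta^{-1}$ is the inverse on functions of mean zero. By \eqref{D}, $\curl GX=X$ for every closed field. The kernel $G(x,y)$ is made of a constant and first derivatives of the Green function of $\Delta$. So it is smooth off the diagonal, and $|G(x,y)|\le C|x-y|^{-2}$. For disjoint closed curves, the circulation of $G[\gamma']$ along $\gamma$ is their linking number. This is Gauss's formula in $\Sp$ (cf.\ \cite{DG}):
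\begin{equation}\label{gauss}
\lambda(\gamma,\gamma')=\int_\gamma\int_{\gamma'}\langle G(x,y)\,dy,dx\rangle .
\end{equation}

The \emph{helicity} of a closed field in the Sobolev space $W^{-1/2,2}$ is $H(X)=\langle GX,X\rangle$. It is continuous on that space. If $X=\curl A$ is smooth, then $H(X)=Q(A)$. In particular $H$ changes sign under reflections.

For $0<r<1$, let $P_r$ be the Poisson operator, which multiplies spherical harmonics of degree $k$ by $r^k$. It has a positive kernel, and it commutes with the $e_j$ and with $G$. On $W^{1,2}(B)$ we use the norm
\[
\|u\|^2=\int_B|\nabla u|^2+\int_{\Sp}u^2 .
\]

\begin{lemma}\label{smoothing}
Let $X\ne0$ be a closed field with $E(X)<\infty$, and let $\mu=|X|$. Put
\[
U(x)=\frac1{2\pi^2}\int\frac{d\mu(y)}{|x-y|^2},\qquad U_r(x)=U(rx),\qquad m_r=P_r\mu,\qquad X_r=P_rX .
\]
\begin{enumerate}
\item[i)] $U_r$ is positive, harmonic and smooth on $\overline B$. The field $X_r$ is smooth and divergence-free, and $|X_r|\le m_r=\partial_\nu U_r+U_r$.
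\item[ii)] $U_r\to U$ in $W^{1,2}(B)$ as $r\to1$, and $\|U\|^2=E(X)/2\pi^2$.
\item[iii)] $X_r\to X$ in $W^{-1/2,2}$, and $H(X)=\iint\langle G(x,y)\,dX(y),dX(x)\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu_k$ be the component of degree $k$ of $\mu$. The Gegenbauer expansion of $|x-y|^{-2}$ gives
\begin{equation}\label{gegenbauer}
U(rx)=\sum_k\frac{r^k}{k+1}\,\mu_k(x),\qquad x\in\Sp .
\end{equation}
This and the properties of $P_r$ prove i).

On $\Sp\times\Sp$ we have $|rx-y|^2=r|x-y|^2+(1-r)^2$. Integrate \eqref{gegenbauer} against $\mu$ and let $r\to1$. Dominated convergence gives
\[
\sum_k\frac{\|\mu_k\|_{L^2}^2}{k+1}=\frac{E(X)}{2\pi^2}.
\]
The left hand side is $\|U\|^2$, and ii) follows.

The same computation for the measures $X_j$, which satisfy $|X_j|\le\mu$, shows that $X\in W^{-1/2,2}$. Hence $X_r\to X$ in this space, and $\langle P_rGX,X\rangle\to H(X)$. The kernel of $P_rG$ tends to $G(x,y)$ off the diagonal. It is bounded by $C$ times the Poisson extension of $|\cdot-y|^{-2}$, that is, by $C|rx-y|^{-2}\le Cr^{-1}|x-y|^{-2}$. The diagonal is $\mu\otimes\mu$-null since $E(X)<\infty$. Dominated convergence proves iii).
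\end{proof}

\section{The sharp inequality between energy and helicity}

\subsection{A Bochner identity}

Let $U$ be a positive harmonic function, smooth on $\overline B$. Let $\sigma=\nabla U/U$, regarded as a quaternion, and let $m=\partial_\nu U+U$ on $\Sp$. For $f:\overline B\to\mathbb R^3$ and $v\in\mathbb R^4$ we define
\begin{equation}\label{connection}
\begin{aligned}
\nabla^U_vf&=\partial_vf-3\langle\sigma,v\rangle f+\im(v\bar\sigma f)\\
&=\partial_vf-2\langle\sigma,v\rangle f+\im(v\bar\sigma)\times f ,
\end{aligned}
\end{equation}
and $|\nabla^Uf|^2=\sum_a|\nabla^U_{\q_a}f|^2$.

Geometrically, $f$ lists the components of a self-dual $2$-form, and Lemma \ref{extension} says that this form is closed. The operator $\nabla^U$ is the Levi-Civita connection of the scalar-flat metric $U^2dx^2$, whose boundary has mean curvature $m/U^2$. We will not need these interpretations.

\begin{proposition}\label{bochner}
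Let $f\in V_+$ be smooth and extended harmonically to $\overline B$, and let $A=f/U$. Then
\[
Q(A)-2\int_{\Sp}\frac mU\,|A|^2=\int_BU^{-2}|\nabla^Uf|^2 .
\]
\end{proposition}

\begin{proof}
Write $\nabla^U_vf=\partial_vf-R(v)$. Choose an orthonormal basis $v_a$ with $v_a\bar\sigma=|\sigma|\q_a$. The second expression in \eqref{connection} gives
\[
\sum_a|R(v_a)|^2=4|\sigma|^2|f|^2+|\sigma|^2\sum_{j=1}^3|\q_j\times f|^2=6|\sigma|^2|f|^2 .
\]
The first expression and Lemma \ref{extension} give
\[
\sum_a\langle\partial_af,R(\q_a)\rangle=\frac32\langle\sigma,\nabla|f|^2\rangle-\Big\langle\sum_a\bar\q_a\partial_af,\ \bar\sigma f\Big\rangle=\frac32\langle\sigma,\nabla|f|^2\rangle .
\]
Therefore
\[
|\nabla^Uf|^2=|\nabla f|^2-3\langle\sigma,\nabla|f|^2\rangle+6|\sigma|^2|f|^2
=\tfrac12\,U^2\dv\!\big(U^2\,\nabla(U^{-4}|f|^2)\big),
\]
where the last equality holds because $f$ and $U$ are harmonic. By the divergence theorem and Lemma \ref{extension},
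\begin{align*}
\int_BU^{-2}|\nabla^Uf|^2&=\int_{\Sp}\Big(U^{-2}\langle f,\partial_\nu f\rangle-2U^{-3}|f|^2\partial_\nu U\Big)\\
&=\int_{\Sp}\Big(U^{-2}\langle f,\curl f\rangle-2U^{-3}m|f|^2\Big).
\end{align*}
Finally $\langle A,\curl A\rangle=U^{-2}\langle f,\curl f\rangle$, since $\nabla(1/U)\times f$ is orthogonal to $f$.
\end{proof}

\subsection{The inequality}

The fields $A=f/U$ of Proposition \ref{bochner} need not include a vector potential of a given $X$. However, one of them differs from such a potential by a field on which $Q$ is non-positive, and this is enough.

\begin{proposition}\label{defect}
Let $U$ and $m$ be as above, and let $X$ be a smooth divergence-free field with $|X|\le m$. There is a smooth $f\in V_+$ such that, with $A=f/U$ and $\phi=|f|/U^2$,
\begin{equation}\label{defecteq}
\frac12\|U\|^2-H(X)\ \ge\ \int_BU^{-2}|\nabla^Uf|^2+2\int_{\Sp}mU\Big(\phi-\frac12\Big)^2+\|\Pi(A-GX)\|^2_{L^2}.
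\end{equation}
\end{proposition}

\begin{proof}
The operator $T=\Pi_+U^{-1}\Pi_++(1-\Pi_+)$ on $L^2$ vector fields is bounded and bounded below by a positive constant, so it is invertible. It preserves $V_+$ and $V_+^\perp$. It is also an elliptic pseudodifferential operator of order zero, since the principal symbol of $\Pi_+$ is an orthogonal projection. Hence $f=T^{-1}\Pi_+GX$ is a smooth element of $V_+$, and
\[
\Pi_+(A-GX)=0 .
\]
Expanding $Q(A-GX)$ and using \eqref{negative}, we get
\begin{align*}
H(X)&=2\int_{\Sp}\langle A,X\rangle-Q(A)+Q(A-GX)\\
&\le2\int_{\Sp}m|A|-Q(A)-\|\Pi(A-GX)\|^2_{L^2}.
\end{align*}
Now substitute the value of $Q(A)$ from Proposition \ref{bochner}. Since $|A|=U\phi$ and $\|U\|^2=\int_{\Sp}mU$, completing the square gives \eqref{defecteq}.
\end{proof}

\begin{theorem}\label{ineq}
Every closed field of finite energy satisfies
\[
E(X)\ge4\pi^2|H(X)| .
\]
\end{theorem}

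\begin{proof}
After a reflection we may assume $H(X)\ge0$, and we may assume $X\neq0$. By Lemma \ref{smoothing}, Proposition \ref{defect} applies to $U_r$ and $X_r$. Thus $H(X_r)\le\frac12\|U_r\|^2$. Let $r\to1$.
\end{proof}

\begin{remark}\label{WZ}
Lieb's sharp Hardy--Littlewood--Sobolev inequality \cite{L} gives $E(X)\le(2\pi^2)^{2/3}\|X\|_{L^{3/2}}^2$. So Theorem \ref{ineq} implies
\[
\|X\|_{L^{3/2}}^2\ge2(2\pi^2)^{1/3}|H(X)| ,
\]
which is the three-dimensional case of the inequality of Wang and Zhang \cite{WZ}.
\end{remark}

\subsection{Extremal fields}

Write $x=z_1+z_2\q_2$ with $z_1,z_2\in\mathbb C=\mathbb R+\mathbb R\q_1$. Consider the Killing fields $\xi_{a,b}=(iaz_1,ibz_2)$.

Up to an orientation preserving M\"obius transformation, every nowhere vanishing conformal field on $\Sp$ equals some $\xi_{a,b}$ with $a>0$ and $b\ne0$. Indeed, it extends to a Killing field of the Poincar\'e ball, which has a zero in $\overline B$ and hence in $B$. Moving this zero to the origin, we get an element of $\mathfrak{so}(4)$.

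The $1$-form $\langle\xi,\cdot\rangle/|\xi|^2$ depends only on $\xi$ and the conformal structure. Therefore the family of closed fields $\curl(\xi/|\xi|^2)$ is M\"obius invariant.

\begin{proposition}\label{seifert}
Let $\xi=\xi_{a,b}$ with $ab\ne0$, and let $X=\curl(\xi/|\xi|^2)$. Then
\[
X=\frac{2ab}{|\xi|^4}\,\xi,\qquad H(X)=2ab\int_{\Sp}|\xi|^{-4},\qquad E(X)=4\pi^2|H(X)| .
\]
\end{proposition}

\begin{proof}
The form $\alpha=\langle\xi,\cdot\rangle/|\xi|^2$ is invariant under the flow of $\xi$, and $\alpha(\xi)=1$. So $\iota_\xi d\alpha=0$, which means that $X=h\xi$ for a function $h$. Moreover $h=\alpha(X)=|\xi|^{-4}\langle\xi,\curl\xi\rangle$. We have
\[
\xi=\tfrac{a+b}2\,\xi_{1,1}+\tfrac{a-b}2\,\xi_{1,-1},
\]
where $\xi_{1,\pm1}$ are unit fields with $\curl\xi_{1,\pm1}=\pm2\xi_{1,\pm1}$. Thus $\langle\xi,\curl\xi\rangle=2ab$, and the first two formulas follow.

For the third we may assume $a,b>0$. Let $t=|z_1|^2-|z_2|^2$ and $s=(b-a)/(b+a)$, so that $|\xi|^2=\frac14(a+b)^2(1-2st+s^2)$. The generating function of the Legendre polynomials $p_k$ gives
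\[
\frac1{|\xi|}=\frac2{a+b}\sum_ks^kp_k(t),\qquad\frac{ab}{|\xi|^3}=\frac2{a+b}\sum_k(2k+1)s^kp_k(t).
\]
The function $p_k(t)$ is a spherical harmonic of degree $2k$ on $\Sp$. By \eqref{gegenbauer}, the potential of $|X|=2ab|\xi|^{-3}$ is $U=2/|\xi|$ on $\Sp$. Hence $E(X)=2\pi^2\int_{\Sp}|X|\,U=4\pi^2H(X)$.
\end{proof}

\begin{theorem}\label{equality}
A closed field $X\ne0$ of finite energy satisfies $E(X)=4\pi^2|H(X)|$ if and only if $X=\curl(\xi/|\xi|^2)$ for a nowhere vanishing conformal vector field $\xi$.
\end{theorem}

\begin{proof}
The condition is sufficient by Proposition \ref{seifert} and M\"obius invariance. For the converse we may assume $H(X)>0$. Apply Proposition \ref{defect} to $U_r$ and $X_r$, and let $f_r$, $A_r=f_r/U_r$ and $\phi_r$ be the resulting functions on $\overline B$. By Lemma \ref{smoothing}, the three terms on the right of \eqref{defecteq} tend to $0$ as $r\to1$.

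\emph{Step 1: passage to the limit.} By \eqref{connection} we have $\langle\nabla^{U_r}_vf_r,f_r\rangle=\frac12U_r^4\,\partial_v\phi_r^2$. Hence $U_r|\nabla\phi_r|\le U_r^{-1}|\nabla^{U_r}f_r|$ almost everywhere, and this tends to $0$ in $L^2(B)$. For a Lipschitz function $\psi$, integration by parts gives
\[
\|U_r\psi\|^2=\int_BU_r^2|\nabla\psi|^2+\int_{\Sp}m_rU_r\psi^2 .
\]
Taking $\psi=\phi_r-\frac12$, we find that $|A_r|=U_r\phi_r\to U/2$ in $W^{1,2}(B)$. Again by \eqref{connection},
\begin{gather*}
|\nabla A_r|\le U_r^{-1}|\nabla^{U_r}f_r|+\sqrt3\,\phi_r|\nabla U_r|,\\
\phi_r|\nabla U_r|\le|\nabla(U_r\phi_r)|+U_r|\nabla\phi_r| .
\end{gather*}
So $A_r$ is bounded in $W^{1,2}(B)$. Along a sequence $r\to1$ it converges weakly to some $A$, and strongly in $L^2(B)$ and $L^2(\Sp)$.

The harmonic functions $f_r=U_rA_r$ then converge smoothly on compact subsets of $B$ to $f=UA$, and
\[
\nabla^Uf=0,\qquad|f|=U^2/2\qquad\text{in }B .
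\]
Also $\curl A_r-X_r=\curl\Pi(A_r-GX_r)$ tends to $0$ as a distribution on $\Sp$. Therefore $X=\curl(A|_{\Sp})$.

\emph{Step 2: the limit is polynomial.} Put $\xi=4f/U^3$. Then $|\xi|=2/U$ and $A=\xi/|\xi|^2$. The equation $\nabla^Uf=0$ becomes
\begin{equation}\label{twistor}
\partial_v\xi=\im(v\beta)\quad\text{for all }v,\qquad\text{where }\beta=-\bar\sigma\xi .
\end{equation}
Let $\beta_0$ and $\vec\beta$ be the real and imaginary parts of $\beta$. Then $\partial_0\xi=\vec\beta$, and $\partial_j\xi=\beta_0\q_j+\q_j\times\vec\beta$ for $j=1,2,3$. In particular
\[
\partial_j\xi_k+\partial_k\xi_j=2\beta_0\delta_{jk},\qquad\partial_0\xi=-\frac12\sum_{j=1}^3\q_j\times\partial_j\xi .
\]
The first equation says that $\xi$ is a conformal field on each slice $x_0=\text{const}$. By Liouville's theorem, its third derivatives in $x_1,x_2,x_3$ vanish. By the second equation, all its third derivatives vanish. So $\xi$ is a polynomial, and $\beta$ is one too.

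\emph{Step 3: boundary values.} If $\xi$ vanished at some $x_*\in\overline B$, we would have $U\ge c/|x-x_*|$ with $c>0$. This contradicts $U\in W^{1,2}(B)\subset L^4(B)$. Hence $A=\xi/|\xi|^2$ is smooth on $\overline B$.

Taking $v=\q_jx$ in \eqref{twistor} shows that $e_j\xi_k+e_k\xi_j=2\operatorname{Re}(x\beta)\,\delta_{jk}$ on $\Sp$. The $e_k$ are Killing fields, so this means that $\sum\xi_ke_k$ is a conformal field of $\Sp$. By Step 1, $X=\curl(\xi/|\xi|^2)$.
\end{proof}

\section{Average linking of random curves}

Let $\mathcal C$ be the set of Lipschitz maps $\mathbb R/\mathbb Z\to\Sp$, with the uniform metric. For $\gamma\in\mathcal C$, let $|\gamma|$ be its length measure on $\Sp$, counted with multiplicity. The cross energy is
\[
E(\gamma,\gamma')=\iint|x-y|^{-2}\,d|\gamma|(x)\,d|\gamma'|(y)\ \ge\ \tfrac14\len(\gamma)\len(\gamma').
\]

\begin{lemma}\label{lsc}
The function $E$ is lower semicontinuous on $\mathcal C\times\mathcal C$. It is infinite for two non-constant curves with a common point.
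\end{lemma}

\begin{proof}
For continuous $\varphi\ge0$, the weighted length $\int\varphi\,d|\gamma|$ is lower semicontinuous in $\gamma$. For each $T>0$, the kernel $\min\{T,|x-y|^{-2}\}$ is a uniform limit from below of finite sums of products $\varphi(x)\psi(y)$ with $\varphi,\psi\ge0$ continuous. So $E$ is a supremum of lower semicontinuous functions.

If both curves pass through $x_*$, then for small $t$ each has length at least $t/2$ in the ball of radius $t/2$ about $x_*$. Thus $|\gamma|\otimes|\gamma'|\{|x-y|\le t\}\ge t^2/4$, and integration against $2t^{-3}dt$ diverges.
\end{proof}

Let $p,q\ge1$ be coprime. The \emph{regular fibres} of $\xi_{p,q}$ are its orbits
\[
t\mapsto(e^{ipt}z_1,e^{iqt}z_2),\qquad0\le t\le2\pi,\quad z_1z_2\ne0 .
\]
Any two of them have linking number $pq$, and any $n$ of them form the torus link $T(np,nq)$. Let $\rho_{p,q}$ be the law of the fibre through a random point whose density is proportional to $|\xi_{p,q}|^{-4}$. In particular $\rho_{1,1}$ is the uniform distribution on the Hopf fibres.

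\begin{theorem}\label{random}
Let $\rho$ be a Borel probability measure on the non-constant curves in $\mathcal C$, with $\iint E\,d\rho\,d\rho<\infty$. Then almost every pair of curves is disjoint, $\lambda$ is integrable, and
\[
\iint E(\gamma,\gamma')\,d\rho(\gamma)\,d\rho(\gamma')\ \ge\ 4\pi^2\left|\iint\lambda(\gamma,\gamma')\,d\rho(\gamma)\,d\rho(\gamma')\right| .
\]
Equality holds for each $\rho_{p,q}$.

Conversely, suppose that equality holds and that the average linking number is positive. Then, after an orientation preserving M\"obius transformation, there are coprime $p,q\ge1$ with the following properties. Almost every curve is a regular fibre of $\xi_{p,q}$, traversed a positive number of times, and the measure $\int|\gamma|\,d\rho$ has density proportional to $|\xi_{p,q}|^{-3}$.
\end{theorem}

\begin{proof}
Almost every pair is disjoint by Lemma \ref{lsc}. The measure $\mu=\int|\gamma|\,d\rho$ is finite, and $E(\mu)=\iint E\,d\rho\,d\rho$. The closed field $X=\int[\gamma]\,d\rho$ satisfies $|X|\le\mu$. By \eqref{gauss}, Lemma \ref{smoothing} iii) and Fubini's theorem, $\lambda$ is integrable and $H(X)=\iint\lambda\,d\rho\,d\rho$. Theorem \ref{ineq} gives
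\[
4\pi^2|H(X)|\le E(X)\le E(\mu).
\]

For $\rho_{p,q}$, the field $X$ is a positive multiple of $\xi_{p,q}/|\xi_{p,q}|^4$, and $|X|=\mu$. So equality holds by Proposition \ref{seifert}.

Now suppose that equality holds and $H(X)>0$. Then $|X|=\mu$, because the kernel is positive. By Theorem \ref{equality} and Proposition \ref{seifert} we may assume $X=2ab\,\xi/|\xi|^4$, where $\xi=\xi_{a,b}$ and $a,b>0$. Testing $X$ against $\xi/|\xi|$ gives
\[
\int\Big(\int_\gamma\big\langle\xi/|\xi|,dx\big\rangle\Big)d\rho=|X|(\Sp)=\int\len(\gamma)\,d\rho .
\]
So almost every curve is positively tangent to $\xi$. It is therefore a closed orbit, possibly traversed several times. The two circles $z_1z_2=0$ are $\mu$-null, so almost every curve lies outside them. Hence $a/b$ is rational, and the assertion follows.
\end{proof}

\section{Links with many components}

In this section a \emph{link} is a finite family $L=(K_1,\dots,K_n)$ of pairwise disjoint non-constant curves in $\mathcal C$. We write $E_{ij}=E(K_i,K_j)$ and $\lambda_{ij}=\lambda(K_i,K_j)$. The \emph{empirical law} of $L$ is $\frac1n\sum\delta_{K_i}$, where the curves are parametrized with constant speed. M\"obius transformations are assumed to preserve orientation.

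Theorem \ref{random} does not apply to an empirical law, since the diagonal has infinite energy. We will apply it to limits of such laws.

\subsection{Compactness modulo the M\"obius group}

\begin{proposition}\label{compact}
Consider a sequence of links whose number $n$ of components tends to infinity. Suppose there are constants $C,c>0$ such that
\begin{enumerate}
\item[a)] $\sum_{i\ne j}E_{ij}\le Cn^2$, and
\item[b)] for each partition $\{1,\dots,n\}=I\sqcup J$, at least $c|I||J|$ pairs $(i,j)\in I\times J$ have $\lambda_{ij}\ne0$.
\end{enumerate}
After applying M\"obius transformations and passing to a subsequence, the empirical laws converge weakly to a probability measure $\rho$ on the non-constant curves. For every $\ell\ge1$,
\begin{align}
\iint E\,d\rho\,d\rho&\le\liminf\frac1{n^2}\sum_{i\ne j}E_{ij},\label{lim1}\\
\iint\min\{\lambda,\ell\}\,d\rho\,d\rho&\ge\limsup\frac1{n^2}\sum_{i\ne j}\min\{\lambda_{ij},\ell\}.\label{lim2}
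\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: normalization.} Project the link stereographically to $\mathbb R^3$ from a point outside it. Let $I$ index the $\lfloor n/2\rfloor$ components of smallest Euclidean diameter, and let $J$ index the others. By b), some $K_i$ with $i\in I$ links at least $cn/2$ of the curves in $J$. After a similarity, $K_i$ contains the origin and has diameter $1$.

Each of those $cn/2$ curves has diameter at least $1$. It meets the closed unit ball, because that ball contains $K_i$. So it contains two points at distance $1/2$ in the ball of radius $3/2$. Back in $\Sp$, at least $cn/2$ components have diameter at least $c_0$, a universal positive constant.

\emph{Step 2: convergence.} For each $i$ we now have
\[
\sum_{j\ne i}E_{ij}\ge\tfrac14\len(K_i)\,c_0\,(cn/2-1).
\]
By a), the mean length of the components is bounded. The curves with Lipschitz constant at most $\Lambda$ form a compact subset of $\mathcal C$, so the empirical laws $\rho_n$ are tight. Pass to a subsequence converging to some $\rho$. Then $\rho_n\otimes\rho_n\to\rho\otimes\rho$, and $\rho\{\diam\ge c_0\}\ge c/2$.

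For $T>0$, the function $\min\{E,T\}$ is lower semicontinuous by Lemma \ref{lsc}. The terms $i=j$ contribute at most $T/n$ to its integral against $\rho_n\otimes\rho_n$. Letting $n\to\infty$ and then $T\to\infty$ gives \eqref{lim1}. In particular $\iint E\,d\rho\,d\rho<\infty$.

\emph{Step 3: the curves do not collapse.} Let $\alpha$ be the $\rho$-measure of the constant curves. By Step 2, $\alpha<1$. Suppose that $\alpha>0$. For $0<s<1$ consider the closed set
\[
Z_s=\{(\gamma,\gamma')\ |\ \diam\gamma\le s,\ \ \diam\gamma'\ge s,\ \ \operatorname{dist}(\gamma,\gamma')\le s\}.
\]
A curve of diameter at most $s$ lies in a closed ball of radius $s$ centred on it. Any curve linking it must meet this ball. Apply b) to the partition according to whether $\diam K_i\le s$. If $\rho\{\diam=s\}=0$, we obtain in the limit
\[
\rho\otimes\rho\,(Z_s)\ge c\,\rho\{\diam\le s\}\,\rho\{\diam>s\}.
\]
Take a sequence of such $s$ tending to $0$. By Fatou's lemma, the pairs lying in infinitely many $Z_s$ have measure at least $c\,\alpha(1-\alpha)>0$. In such a pair, $\gamma$ is constant, and $\gamma'$ is a non-constant curve through the point $\gamma$.

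By Fubini's theorem, some point of $\Sp$ lies on a set of non-constant curves of positive $\rho$-measure. Lemma \ref{lsc} then gives $\iint E\,d\rho\,d\rho=\infty$, a contradiction. So $\alpha=0$, and almost every pair is disjoint.

\emph{Step 4: linking numbers.} The function $\min\{\lambda,\ell\}$ is locally constant on the open set of disjoint pairs. Extend it by the value $\ell$ to the other pairs. The extension is upper semicontinuous and bounded above, and the added pairs form a $\rho\otimes\rho$-null set. This gives \eqref{lim2}.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{main}
For every integer $\ell\ge1$ and every $\e>0$ there is $n_0$ such that all links with $n\ge n_0$ components satisfy
\[
\sum_{i\ne j}E(K_i,K_j)\ \ge\ 4\pi^2\sum_{i\ne j}\min\{\lambda(K_i,K_j),\ell\}-\e n^2 .
\]
\end{theorem}

\begin{proof}
For a set $S$ of components, put
\[
F(S)=\sum_{i\ne j\in S}\big(4\pi^2\min\{\lambda_{ij},\ell\}-E_{ij}\big)\ \le\ 4\pi^2\ell|S|^2 .
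\]
Suppose that for arbitrarily large $n$ there is a link with $n$ components and $F>\e n^2$. We look for sublinks to which Proposition \ref{compact} applies.

In each of these links, choose a non-empty $S$ maximizing $F(S)/|S|^{3/2}$. Let $M$ be the maximum and let $N=|S|$. Then $M\ge\e\sqrt n\ge\e\sqrt N$, and also $M\le4\pi^2\ell\sqrt N$. So $N\to\infty$, and
\begin{equation}\label{violation}
F(S)\ge\e N^2 .
\end{equation}
In particular the sublinks $S$ satisfy a), with $C=4\pi^2\ell$.

Let $S=I\sqcup J$ with $|I|\le|J|$. By maximality,
\begin{align*}
F(S)-F(I)-F(J)&\ge M\big(N^{3/2}-|I|^{3/2}-|J|^{3/2}\big)\\
&\ge M|I|\big(\sqrt N-\sqrt{|I|}\big)\ge\frac\e4\,|I|\,N .
\end{align*}
The left hand side is at most $8\pi^2\ell$ times the number of linked pairs in $I\times J$. Thus b) holds with $c=\e/(32\pi^2\ell)$.

Let $\rho$ be a limit given by Proposition \ref{compact}. By \eqref{lim1}, \eqref{lim2} and \eqref{violation},
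\[
4\pi^2\iint\lambda\,d\rho\,d\rho-\iint E\,d\rho\,d\rho\ \ge\ \e .
\]
This contradicts Theorem \ref{random}.
\end{proof}

\begin{remark}
The truncation is necessary. Let $K_1$ be a great circle, let $K_2$ be close to a $k$-fold cover of its polar circle, and let the other components be tiny and unlinked. Then $\sum_{i\ne j}E_{ij}$ is close to $4\pi^2k$, whereas $4\pi^2\sum_{i\ne j}\lambda_{ij}=8\pi^2k$. We may take $k$ much larger than $n^2$.
\end{remark}

\subsection{Minimal energy of torus links}

\begin{theorem}\label{torus}
Let $p,q\ge1$ be coprime, and let $E_n(p,q)$ be the infimum of the M\"obius energy over the smooth links isotopic to $T(np,nq)$. Then
\[
\lim_{n\to\infty}\frac{E_n(p,q)}{n^2}=4\pi^2pq .
\]
In particular, the constant $4\pi^2$ in Theorem \ref{main} is optimal for every $\ell$.
\end{theorem}

\begin{proof}
The components of such a link can be oriented so that all linking numbers equal $pq$. The terms $E(K_i)$ in \eqref{split} are non-negative \cite{FHW}. So Theorem \ref{main}, with $\ell=pq$, gives $\liminf E_n(p,q)/n^2\ge4\pi^2pq$.

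For the upper bound, let $\mathcal F_\eta$ be the set of fibres of $\xi_{p,q}$ with $|z_1z_2|\ge\eta$. Its measure $w_\eta=\rho_{p,q}(\mathcal F_\eta)$ tends to $1$ as $\eta\to0$. These fibres form a compact family of smooth knots, so their energies are bounded by a constant $C_\eta$.

Choose $n$ fibres independently, with the law $\rho_{p,q}$ conditioned on $\mathcal F_\eta$. Almost surely they are distinct, and so they form $T(np,nq)$. By the equality in Theorem \ref{random}, the expected energy of this link is at most
\[
C_\eta\,n+4\pi^2pq\,w_\eta^{-2}\,n(n-1).
\]
Let $n\to\infty$ and then $\eta\to0$. The last assertion follows by taking $p=q=1$.
\end{proof}

\subsection{Convergence to the Hopf fibration}

In the next statement, curves are regarded as compact subsets of $\Sp$, with the Hausdorff metric.

\begin{theorem}\label{hopf}
Let $L_n$ be links with $n$ components such that $\lambda_{ij}\ge1$ for all $i\ne j$, and
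\[
\sum_{i\ne j}E_{ij}\le(4\pi^2+o(1))\,n^2 .
\]
Then there are M\"obius transformations $\Phi_n$ such that the empirical laws of $\Phi_n(L_n)$ converge weakly to the uniform distribution on the fibres of the Hopf fibration. This applies to any links $L_n$ of type $T(n,n)$ with $E(L_n)\le E_n(1,1)+o(n^2)$.
\end{theorem}

\begin{proof}
Weak convergence of these laws is metrizable. So it suffices to show that every subsequence has a further subsequence for which the conclusion holds.

Proposition \ref{compact} applies with $c=1$. Let $\rho$ be a limit. By \eqref{lim2} with $\ell=1$, we have $\lambda\ge1$ for almost every pair. By \eqref{lim1} and Theorem \ref{random},
\[
4\pi^2\le4\pi^2\iint\lambda\,d\rho\,d\rho\le\iint E\,d\rho\,d\rho\le4\pi^2 .
\]
Thus $\lambda=1$ almost everywhere, and $\rho$ is extremal in Theorem \ref{random}.

After one more M\"obius transformation, almost every curve $\gamma$ is a $k(\gamma)$-fold cover of a regular fibre of some $\xi_{p,q}$. Then $k(\gamma)k(\gamma')pq=1$ for almost every pair, which forces $p=q=k=1$. Finally $\int|\gamma|\,d\rho$ is a multiple of the volume, so the Hopf fibres are uniformly distributed.

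The last assertion follows from Theorem \ref{torus} and \eqref{split}.
\end{proof}

\begin{remark}
These results concern the limit of many components. They do not decide whether, for a fixed $n\ge3$, the minimizers of type $T(n,n)$ consist exactly of Hopf fibres. Nor do they decide whether $E(K,K')\ge2\pi^2|\lambda(K,K')|$ for every pair of curves, which would extend the theorem of \cite{AMN} to all linking numbers.
\end{remark}

\end{document}
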